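\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\dd}{\mathrm{d}}
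\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sdeg}{sdeg}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{The Morse index of harmonic and Willmore two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Morse index and the nullity of all harmonic two-spheres in symmetric spaces of compact type, and of all immersed Willmore two-spheres in $S^n$. Both problems are reduced to finite dimensional linear algebra, using holomorphic data which a harmonic map into a non-compact symmetric space shares with its compact dual. In both cases $2\ind+\nul$ depends only on the energy. For a Willmore sphere it equals $(n-2)\W/\pi$. As applications, we classify the stable Willmore spheres in every codimension, and we show that the index of harmonic spheres is comparable to their energy exactly when the target has trivial $\pi_2$.
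\end{abstract}
\maketitle

{\bf Keywords:} Morse index; Jacobi fields; finite uniton type; compact dual; Willmore spheres.

MSC(2020): 58E20; 53C43; 53A31; 53C35

\tableofcontents

\section{Introduction}

Harmonic two-spheres in compact symmetric spaces can be written down in terms of rational functions, by the work of Uhlenbeck \cite{Uh}, Segal \cite{Se} and Burstall and Guest \cite{BG}. Willmore two-spheres have been classified by Bryant \cite{Br} in $S^3$, by Ejiri \cite{Ej2} and Montiel \cite{Mo} in $S^4$, and by Ma, Pedit and Wang \cite{MPW} in $S^n$. For variational purposes one also needs the Morse index and the nullity of these critical points, and about these much less is known.

For harmonic spheres, the stable ones were determined by Burstall, Rawnsley and Salamon \cite{BRS}. Beyond stability, the problem has been studied target by target. For round spheres, Ejiri \cite{Ej1} computed the index of the examples of constant curvature, Montiel and Ros \cite{MR} and Ejiri and Kotani \cite{EK} treated the operator attached to a meromorphic function, and Karpukhin \cite{Ka} proved lower bounds which are linear in the energy. Lower bounds for $\C P^n$ are due to Eells and Wood \cite{EW} and to Oliver \cite{Ol}. Recent papers deal with two-spheres in $S^{2n}$ \cite{BM}, with spheres of constant curvature in $\C P^n$ \cite{CH}, and with homogeneous spheres in hyperquadrics \cite{CHY}.

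For a non-round Willmore sphere in $S^3$ of energy $4\pi m$ the index is $m-3$, by the work of Michelat \cite{Mi}, Hirsch and M\"ader-Baumdicker \cite{HM}, and Hirsch, Kusner and M\"ader-Baumdicker \cite{HKM}. These proofs use that the surface is an inverted minimal surface, which is no longer true in higher codimension. For the Willmore stability of minimal surfaces in $S^n$ see \cite{We,KW}.

The goal of this paper is to solve both index problems without restriction on the symmetric space or on the codimension. We start from the idea of Dorfmeister and Wang \cite{DW,DW2} that the meromorphic extended frame of a harmonic map does not see the real form, so that the theory of finite uniton type carries over from compact to non-compact targets. They use this to describe potentials. We apply it to the second variation. The frame determines two holomorphic subbundles $A\subset B$ of a trivial bundle of finite rank with $\partial A\subset B$, and hence a linear map of finite dimensional spaces
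\[
\Theta: H^1(M,A)\longrightarrow H^1(M,B\otimes K_M)
\]
induced by $\partial$. On $M=S^2$ it is a differential operator acting on vectors of polynomials, up to transposition (see \eqref{eq-transpose}).

\begin{theorem}\label{thm-A}
Let $\F:S^2\to G/K$ be a harmonic map into a Riemannian symmetric space of compact type. Then $\ind\F=\rk\Theta$, and
\[
2\ind\F+\nul\F=\dim G/K+\frac1{2\pi}\int_{S^2}\tr(\F^*\Ric)\,\dd A .
\]
\end{theorem}

Theorem \ref{thm-genus} extends the last formula to maps of finite uniton type of any genus.

For an immersion $y:S^2\to S^n$ put $\W(y)=\int(|H|^2+1)\,\dd A$, so that round spheres have $\W=4\pi$. Index and nullity of a Willmore immersion refer to the Hessian of $\W$ on all normal fields, and ``stable'' means index zero. The conformal Gauss map of $y$ is a harmonic map into a non-compact symmetric space with an indefinite metric. We denote its compact dual by $\F_U$.

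\begin{theorem}\label{thm-B}
Let $y:S^2\to S^n$, $n\geq3$, be a Willmore immersion. Then
\begin{equation}\label{eq-B1}
2\ind y+\nul y=(n-2)\,\frac{\W(y)}{\pi}.
\end{equation}
Moreover, with the holomorphic bundle $\bP$ defined in \eqref{eq-P},
\begin{equation}\label{eq-B2}
\ind y=\ind\F_U+h^0(\bP)-\frac{\W(y)-4\pi}{\pi}.
\end{equation}
\end{theorem}

An estimate for the rank of $\Theta$ then gives the following applications.

\begin{theorem}\label{thm-C}\
\begin{enumerate}
\item Let $G/K$ be of compact type. There exists $c>0$ such that every harmonic two-sphere in $G/K$ has index at least $c$ times its energy if and only if $\pi_2(G/K)=0$.
\item Every non-round Willmore immersion $y:S^2\to S^n$ with $n\geq5$ satisfies
\[
\ind y\geq(n-4)\,\frac{\W(y)-6\pi}{4\pi}>0 .
\]
\item A Willmore immersion $y:S^2\to S^n$ is stable if and only if it is round, or $n=4$ and it is superconformal.
\end{enumerate}
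\end{theorem}

We claim no priority for the specializations of these theorems to the situations treated in the papers above. In particular, the case $n=3$ of (3) is quoted from \cite{HKM}. Branched Willmore spheres are not considered.

Several tools are borrowed. The bundles $A$ and $B$ come from Segal's Grassmannian model \cite{Se}. The $\bar\partial$-form of the second variation is that of \cite{MM,BR}. The complex $A\to B\otimes K_M$ is modelled on the filtered de Rham complex of a variation of Hodge structure \cite{Zu}. The description of Jacobi fields by meromorphic data goes back to \cite{MR,EK}, and signatures of period forms occur in the index theory of periodic minimal surfaces \cite{ES}. Relative Morse indices are standard for strongly indefinite functionals \cite{Ab}. The new ingredient is Theorem \ref{thm-index}, which holds for Hermitian forms of every signature and therefore treats all real forms at once.

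The paper is organized as follows. Section 2 recalls the loop group theory and constructs $A$ and $B$. Section 3 proves the index theorem for such pairs. Section 4 treats compact symmetric spaces. Section 5 treats non-compact ones and Willmore spheres, and ends with examples.

\section{Review of harmonic maps of finite uniton type}

Throughout, $M$ is a compact connected Riemann surface of genus $g$ with canonical bundle $K_M$. Let $G$ be a connected real semisimple Lie group, compact or not, and let $G/K$ be a symmetric space with involution $\sigma$ and decomposition $\fg=\fk\oplus\fp$. We use the invariant form $(a,b)=-\tr(\ad a\ad b)$ and its Hermitian extension $\langle a,b\rangle=(a,\bar b)$. Then $\Ric=\frac12(\,,)$ on $\fp$. On a space of compact type, any other symmetric metric is obtained by rescaling the irreducible factors. This changes neither $\Ric$, nor the harmonic maps, nor their index and nullity.

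For $1$-forms with values in a Hermitian bundle, $\langle\!\langle\omega,\eta\rangle\!\rangle$ is the conformally invariant $L^2$ product, and $\|\omega\|^2=\langle\!\langle\omega,\omega\rangle\!\rangle$. {\em If the metric is indefinite, $\|\omega\|^2$ may be negative.} The $(1,0)$ and $(0,1)$ parts of $\omega$ are denoted by $\omega'$ and $\omega''$.

\subsection{Harmonic maps and their second variation}

Let $\F:M\to G/K$ be a map with $\F(z_0)=eK$, let $F$ be a local frame and $\alpha=F^{-1}\dd F$. The bundles $\underline\fk=\Ad F(\fk)$ and $\underline\fp=\Ad F(\fp)\cong\F^*T(G/K)$ are globally defined, and so is the form $\beta=\Ad F(\alpha_\fp)$, which represents $\dd\F$. On $M\times\fg$ we have $\dd=D+\ad\beta$, where the connection $D$ preserves $\underline\fk$ and $\underline\fp$. The map $\F$ is harmonic if and only if $D_{\bar z}\beta_z=0$, or equivalently if all the connections
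\[
\dd_\lambda=D+\lambda^{-1}\ad\beta'+\lambda\ad\beta'',\qquad\lambda\in\C^*,
\]
are flat. In this case the Hessian of the energy $\frac12\|\beta\|^2$ is
\begin{equation}\label{eq-hess}
\Hess(u,u)=\|Du\|^2-\|[\beta,u]\|^2,\qquad u\in\Gamma(\underline\fp).
\end{equation}
See \cite{BR} for these facts. We always extend Hessians to Hermitian forms, which preserves index and nullity. We put
\[
\rho(\F)=\frac1{2\pi}\int_M\tr(\F^*\Ric)\,\dd A=\frac1{4\pi}\|\beta\|^2 .
\]

\subsection{Finite uniton type and the compact dual}

On the universal cover, let $\Psi(z,\lambda)$ be the solution of $\dd\circ\Psi=\Psi\circ\dd_\lambda$ with $\Psi(z_0,\lambda)=\mathrm{id}$. In terms of an extended frame, $\Psi=\Ad(F_\lambda F_1^{-1})$. It is holomorphic in $\lambda\in\C^*$ and lies in $\Ad G$ for $|\lambda|=1$. We use the definition of \cite{DW} in the adjoint representation.

\begin{definition}
The harmonic map $\F$ is of {\em finite uniton type} if $\Psi$ is single valued on $M$ and is a Laurent polynomial in $\lambda$.
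\end{definition}

\begin{theorem}[\cite{Uh,DW,DW2}]\label{thm-fut}
Every harmonic map $S^2\to G/K$ is of finite uniton type.
\end{theorem}

\begin{proof}
Since we admit outer symmetric spaces, we include an argument in the manner of \cite{Uh}. For $v\in\fg^\C$ write $\Psi^{-1}v=\sum\lambda^ju_j$. This section is $\dd_\lambda$-parallel, so
\[
D_zu_j=-[\beta_z,u_{j+1}],\qquad D_{\bar z}u_j=-[\beta_{\bar z},u_{j-1}].
\]
Since $u_j(z_0)=0$ for $j\ne0$, induction shows that $u_j$ vanishes to order at least $|j|$ at $z_0$. All $u_j$ solve $D_{\bar z}D_zu=[\beta_z,[\beta_{\bar z},u]]$. The solution space of this equation is finite dimensional, and by unique continuation its non-zero elements have bounded order of vanishing at $z_0$. Hence $\Psi^{-1}$ is a Laurent polynomial, and so is its transpose $\Psi$.
\end{proof}

We also recall the duality theorem; see \cite{DW2} and \cite[Section 3.3]{DW}.

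\begin{theorem}\label{thm-dual}
Let $G/K$ be a non-compact inner symmetric space, $U$ a $\sigma$-invariant compact real form of $G^\C$, and $\F:S^2\to G/K$ a harmonic map. Decompose its local extended frames as $F_\lambda=F_US_+$, with $F_U\in\Lambda U_\sigma$ and $S_+\in\Lambda^+G^\C_\sigma$. Then the $F_U$ are local extended frames of a harmonic map $\F_U:S^2\to U/(U\cap K^\C)$, which has the same normalized potential as $\F$.
\end{theorem}

Here $\Lambda U_\sigma$ is the twisted loop group of $U$, and $\Lambda^+G^\C_\sigma$ consists of the twisted loops which extend holomorphically to the unit disc.

\subsection{The horizontal pair of a harmonic map}

\begin{definition}
Let $\V$ be a finite dimensional complex vector space with a non-degenerate Hermitian form. A {\em horizontal pair} consists of holomorphic subbundles $A\subset B$ of $M\times\V$ with non-degenerate fibres, such that $\partial\,\Gamma(A)\subset\Omega^{1,0}(B)$. We put $E=B\cap A^\perp\cong B/A$.
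\end{definition}

On $\V$-valued $1$-forms consider the Hermitian form
\[
\sh(\omega,\eta)=\langle\!\langle\omega',\eta'\rangle\!\rangle-\langle\!\langle\omega'',\eta''\rangle\!\rangle=i\int_M\langle\omega\wedge\eta\rangle .
\]
By Stokes' theorem, a form is closed if and only if it is $\sh$-orthogonal to all exact forms. For $u\in\Gamma(E)$ the form $\bar\partial u$ has values in $B$, and $\partial u$ has values in $A^\perp$. Hence
\[
\dd u=\nabla u+S'u+S''u,\qquad \nabla u\in\Omega^1(E),\quad S'u\in\Omega^{1,0}(B^\perp),\quad S''u\in\Omega^{0,1}(A).
\]
Since $\sh(\dd u,\dd u)=0$, the two expressions in
\begin{equation}\label{eq-Q}
Q(u,u):=\|\nabla'u\|^2-\|S''u\|^2=\|\nabla''u\|^2-\|S'u\|^2
\end{equation}
agree. We call $Q$ the {\em index form} of the pair.

\begin{proposition}\label{prop-pair}
A harmonic map $\F$ of finite uniton type determines a horizontal pair with the following properties.
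\begin{enumerate}
\item There are isometric identifications under which $E=\underline\fp^\C$, $\nabla=D$, $S'=\ad\beta'$ and $S''=\ad\beta''$. In particular $2Q=\Hess$. The image of the bundle map $A\to B/A$ induced by $\partial_z$ is $[\beta_z,\underline\fk^\C]$.
\item $\deg A=\deg B=-\frac12\rho(\F)$.
\item In the situation of Theorem \ref{thm-dual}, the maps $\F$ and $\F_U$ have the same $\V$, $A$ and $B$. Only the Hermitian form on $\V$ differs.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\fg_j=\fk^\C$ for even $j$ and $\fg_j=\fp^\C$ for odd $j$, and define the bundles $\underline\fg_j$ likewise. Let $\cH=\bigoplus_j\lambda^j\fg_j$ be the space of twisted Laurent polynomials, with the Hermitian form obtained by averaging over $|\lambda|=1$. Put
\[
\cH_j=\bigoplus_{i\geq j}\lambda^i\fg_i,\qquad E_j=\Psi(\lambda^j\underline\fg_j),\qquad W_j=\bigoplus_{i\geq j}E_i=\Ad(F_\lambda)\cH_j .
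\]
At each point of $M$, the space $\cH$ is the orthogonal sum of the $E_j$. For $u\in\Gamma(\underline\fg_j)$ we have
\begin{equation}\label{eq-dE}
\dd(\Psi\lambda^ju)=\Psi\big(\lambda^jDu+\lambda^{j-1}[\beta',u]+\lambda^{j+1}[\beta'',u]\big).
\end{equation}
Thus $\bar\partial W_j\subset W_j$ and $\partial W_j\subset W_{j-1}$.

Suppose that $\Psi^{\pm1}$ involve only powers $\lambda^j$ with $|j|\leq r$. Then $\cH_{j+r}\subset W_j\subset\cH_{j-r}$. Fix $m\geq r+3$ and put
\[
\V=\bigoplus_{|j|<m}\lambda^j\fg_j,\qquad A=W_2\cap\V,\qquad B=W_1\cap\V .
\]
We have orthogonal sums $W_2=A\oplus\cH_m$ and $W_1=B\oplus\cH_m$. The orthogonal projections onto $W_2$ and $W_1$ depend smoothly on the point and preserve $\V$. So $A$ and $B$ are smooth non-degenerate subbundles, and they form a horizontal pair with $E=E_1$. Now (1) follows from \eqref{eq-dE} and \eqref{eq-hess}.

By the Chern--Weil formula, a non-degenerate holomorphic subbundle $C$ of $M\times\V$ has
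\begin{equation}\label{eq-CW}
\deg C=-\frac1\pi\int_M\tr(T^*T)\,\dd x\,\dd y,\qquad T=\pi_{C^\perp}\circ\partial_z|_C,\quad z=x+iy .
\end{equation}
For $C=B$ the map $T$ is $\ad\beta_z$ on $E_1$ and vanishes on the orthogonal complement of $E_1$. For $C=A$ the same holds with $E_2$. The adjoint of $\ad\beta_z$ is $-\ad\beta_{\bar z}$, and the trace of $-\ad\beta_{\bar z}\ad\beta_z$ on each of $\underline\fk^\C$ and $\underline\fp^\C$ is $\frac12(\beta_z,\beta_{\bar z})$. This gives (2).

For (3), note that $\Ad(S_+)^{\pm1}$ are Laurent polynomials by Theorem \ref{thm-fut}, hence polynomials in $\lambda$. So they preserve each $\cH_j$, and both maps have the same $W_j$. It remains to use the same $m$ for both.
\end{proof}

\section{An index theorem for horizontal pairs}

If the metric of $E$ is indefinite, then $Q$ has infinite index. We therefore begin with a relative notion of index. We write $\Index=\dim\ker-\dim\operatorname{coker}$ for operators, and $\ind$ for the negative index of a Hermitian form.

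\subsection{A relative Morse index}

Let $q$ be a Hermitian form on a Hilbert space $\cX$, represented by a bounded self-adjoint Fredholm operator. Let $\cX=\cX_+\oplus\cX_-\oplus\ker q$ be the spectral decomposition, and let $\Pi_q:\cX\to\cX_-\oplus\ker q$ be the projection. An operator is called {\em left Fredholm} if it has closed range and finite dimensional kernel.

\begin{definition}
A bounded operator $T$ from a Hilbert space to $\cX$ is {\em admissible} if it is left Fredholm and $q(Tx,Tx)\leq k(x,x)$ for some compact Hermitian form $k$. We then put
\[
\nu(q,T)=-\Index(\Pi_qT)\in\mathbb Z\cup\{+\infty\}.
\]
If $T$ is the inclusion of a subspace $\cM$, we write $\nu(q,\cM)$.
\end{definition}

This makes sense. Indeed, $q$ is uniformly positive on $\cX_+$, so the Hilbert norms satisfy $|Tx|^2\leq c_1|\Pi_qTx|^2+c_2k(x,x)$, and hence $\Pi_qT$ is left Fredholm. Note that $\nu(q,\{0\})=\ind q+\nul q$.

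\begin{lemma}\label{lem-nu}\
\begin{enumerate}
\item The number $\nu(q,T)$ is invariant under compact perturbations of $T$ and under norm continuous homotopies of admissible operators. If $R$ is Fredholm, then $\nu(q,TR)=\nu(q,T)-\Index R$.
\item Let $\cM$ be a closed subspace on which $q\leq0$, and let $\cM^\perp$ be its $q$-orthogonal space. Then
\[
\nu(q,\cM)=\ind(q|_{\cM^\perp})+\nul q-\dim(\cM\cap\ker q).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) consists of standard properties of the index of semi-Fredholm operators.

For (2), assume first that $\ker q=0$, and renorm $\cX$ so that $q(x,x)=|x_+|^2-|x_-|^2$. Then $\cM$ is the graph of a contraction from a closed subspace of $\cX_-$ to $\cX_+$. Let $\mathcal C$ be the orthogonal complement of this subspace in $\cX_-$, so that $\nu(q,\cM)=\dim\mathcal C$. The space $\cM\oplus\mathcal C$ is the graph of a contraction $\cX_-\to\cX_+$. Its $q$-orthogonal space is the graph of the adjoint contraction, on which $q\geq0$. Since $\cM^\perp=\mathcal C\oplus(\cM\oplus\mathcal C)^\perp$, we get $\ind(q|_{\cM^\perp})=\dim\mathcal C$.

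In general, apply this to the image of $\cM$ in $\cX/\ker q$. It shows that the projection $\cM\to\cX_-$ has kernel $\cM\cap\ker q$ and a cokernel of dimension $\ind(q|_{\cM^\perp})$. Its Fredholm index exceeds that of $\Pi_q|_\cM$ by $\nul q$.
\end{proof}

\subsection{The complex of a horizontal pair}

For a horizontal pair, the exterior derivative restricts to a complex
\begin{equation}\label{eq-complex}
0\to\Gamma(A)\xrightarrow{\ \dd\ }\Omega^{1,0}(B)\oplus\Omega^{0,1}(A)\xrightarrow{\ \dd\ }\Omega^2(B)\to0 .
\end{equation}
It contains the shifted Dolbeault complex of $B\otimes K_M$, and the quotient is the Dolbeault complex of $A$. Hence it is elliptic, and its cohomology spaces $\HH^j$ fit into an exact sequence
\begin{equation}\label{eq-les}
\begin{split}
0\to\HH^0\to H^0(A)&\to H^0(B\otimes K_M)\to\HH^1\\
&\to H^1(A)\xrightarrow{\ \Theta\ }H^1(B\otimes K_M)\to\HH^2\to0 .
\end{split}
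\end{equation}
Put $b_j=\dim\HH^j$, and $\chi(C)=\deg C+(1-g)\rk C$ for any complex vector bundle $C$. Riemann--Roch and Serre duality give
\begin{equation}\label{eq-euler}
b_0-b_1+b_2=\chi(A)+\chi(B^*).
\end{equation}
The form $\sh$ descends to $\HH^1$. We denote its positive index, negative index and nullity there by $\tau_+$, $\tau_-$ and $\tau_0$.

Choose smooth orthogonal splittings $A=A_+\oplus A_-$ and $E=E_+\oplus E_-$ into positive and negative definite subbundles, and put $B_\pm=A_\pm\oplus E_\pm$. The integer $\sdeg A=\deg A_+-\deg A_-$ does not depend on the splitting, and we define $\sdeg B$ likewise.

We regard $Q$ as a form on the Sobolev space $\cX=L^2_1(E)$. Up to terms of lower order it equals $\frac12\|\nabla u\|^2$. So it is Fredholm, its kernel consists of smooth sections, and the inclusion of $L^2_1(E_-)$ is admissible.

\begin{theorem}\label{thm-index}
Every horizontal pair satisfies
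\begin{equation}\label{eq-nul}
\nul Q=\tau_0+b_2-b_0
\end{equation}
and
\begin{equation}\label{eq-main}
\begin{split}
2\nu\big(Q,L^2_1(E_-)\big)-\nul Q={}&(1-g)(\rk E_+-\rk E_-)\\
&-\sdeg A-\sdeg B+\tau_+-\tau_- .
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
{\em Step 1: $Q$ as an intersection form.} Let $\cK$ be the $L^2$ completion of the middle term of \eqref{eq-complex}. The form $\sh$ is non-degenerate on $\cK$. For the Hilbert structure given by our splittings, its negative space $\cK_-$ is the completion of $\Omega^{1,0}(B_-)\oplus\Omega^{0,1}(A_+)$. For a $\V$-valued function $s$ let
\[
\delta s=\pi_B\partial s+\pi_A\bar\partial s
\]
be the $\sh$-orthogonal projection of $\dd s$ to $\cK$.

If $s\in\Gamma(B^\perp)$, then $\delta s=0$, because $\bar\partial B\subset B$ and $\partial A\subset B$. If $a\in\Gamma(A)$, then $\delta a=\dd a$, and so $\sh(\delta a,\delta s)=\sh(\dd a,\dd s)=0$ for all $s$. If $u\in\Gamma(E)$, then $\delta u=\nabla'u+S''u$. Together with \eqref{eq-Q} this gives
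\begin{equation}\label{eq-key}
\sh(\delta s,\delta t)=Q(\pi_Es,\pi_Et).
\end{equation}
From now on we consider $\delta$ on $L^2_1(B)=L^2_1(A)\oplus\cX$. It is left Fredholm, since $\pi_B\partial$ is elliptic. By Stokes' theorem, $\ker\delta$ is the annihilator of the image of $\dd$ in $\Omega^2(B)$. Hence $\dim\ker\delta=b_2$.

{\em Step 2: the nullity.} Let $Z\subset\cK$ be the space of closed forms. Then $Z=(\im\delta)^\perp$, and since $\im\delta$ is closed, $\im\delta=Z^\perp$. By ellipticity, $Z/\dd L^2_1(A)=\HH^1$. Put $Z_0=Z\cap Z^\perp$. The operator $\delta=\dd:L^2_1(A)\to Z_0$ then has Fredholm index $b_0-\tau_0$.

By \eqref{eq-key}, $\delta s$ lies in $Z_0$ if and only if $\pi_Es\in\ker Q$. So
\[
\delta:L^2_1(A)\oplus\ker Q\to Z_0
\]
is surjective with kernel $\ker\delta$, and its Fredholm index is $b_2$. The two indices differ by $\nul Q$, which proves \eqref{eq-nul}.

{\em Step 3: a non-positive subspace.} Put $\mathcal Y=L^2_1(A)\oplus\ker Q\oplus\cX_-$. The subspace $\cM=\delta\mathcal Y=Z_0+\delta\cX_-$ of $\cK$ is closed and non-positive. Since $Z/Z_0$ has finite dimension, $Z+Z^\perp$ is closed, and so $Z_0^\perp=Z+Z^\perp$. Thus every element of $Z_0^\perp$ has the form $\zeta+\delta u_++\delta u_-$ with $\zeta\in Z$ and $u_\pm\in\cX_\pm$. It is orthogonal to $\delta\cX_-$ if and only if $u_-=0$.

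Hence $\cM^\perp=Z+\delta\cX_+$. The two summands are orthogonal and the second is positive, so $\ind(\sh|_{\cM^\perp})=\tau_-$. Lemma \ref{lem-nu} (2) gives
\begin{equation}\label{eq-step3}
\Index(\Pi_\sh\,\delta|_{\mathcal Y})=b_2-\tau_- .
\end{equation}

{\em Step 4: deformation to a differential operator.} For $0\leq t\leq1$ define
\[
T_t:L^2_1(A)\oplus L^2_1(E_-)\to\cK,\qquad T_t(a,u)=\delta\big(a+\Pi_Qu+t(1-\Pi_Q)u\big).
\]
These operators are left Fredholm, because $\delta$ and $\Pi_Q|_{L^2_1(E_-)}$ are. By \eqref{eq-key}, the value of $\sh$ on $T_t(a,u)$ is at most $Q(u,u)$. So they are admissible. By \eqref{eq-step3} and the additivity of the index,
\[
\nu(\sh,T_0)=\tau_--b_2+\nu\big(Q,L^2_1(E_-)\big).
\]
On the other hand, $A\oplus E_-=A_+\oplus B_-$. Up to terms of order zero, $\Pi_\sh T_1$ is the direct sum of a $\bar\partial$-operator on $A_+$ and a $\partial$-operator on $B_-$. Its Fredholm index is $\chi(A_+)+\chi(B_-^*)$. Homotopy invariance now yields
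\[
\nu\big(Q,L^2_1(E_-)\big)=b_2-\tau_--\chi(A_+)-\chi(B_-^*).
\]
Using \eqref{eq-nul}, \eqref{eq-euler} and $b_1=\tau_++\tau_-+\tau_0$, we find that the left side of \eqref{eq-main} equals
\[
\chi(A_-)-\chi(A_+)+\chi(B_+^*)-\chi(B_-^*)+\tau_+-\tau_- .
\]
This is the right side of \eqref{eq-main}.
\end{proof}

\subsection{Horizontal pairs on the two-sphere}

\begin{corollary}\label{cor-sphere}
Let $M=S^2$. Then $\tau_\pm=0$ and, for every signature of $\V$,
\[
\nul Q=\rk E-\deg A-\deg B-2\rk\Theta .
\]
If $\V$ is positive definite, then $\ind Q=\rk\Theta$.
\end{corollary}

\begin{proof}
Closed $\V$-valued $1$-forms on $S^2$ are exact. So $\sh$ vanishes on $\HH^1$, and $\tau_0=b_1$. Since $B$ lies in a trivial bundle, $H^0(B\otimes K_M)=0$. Now \eqref{eq-les} gives
\[
b_0=h^0(A),\qquad b_1=h^1(A)-\rk\Theta,\qquad b_2=\rk B-\deg B-\rk\Theta ,
\]
and the formula for $\nul Q$ follows from \eqref{eq-nul}. In the definite case, \eqref{eq-main} reads $2\ind Q+\nul Q=\rk E-\deg A-\deg B$.
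\end{proof}

By Serre duality and Stokes' theorem, the transpose of $\Theta$ is, up to sign,
\begin{equation}\label{eq-transpose}
\Theta^t:H^0(B^*)\to H^0(A^*\otimes K_M),\qquad(\Theta^ts)(a)=\partial\big(s(a)\big)-s(\partial a).
\end{equation}
Let $\fz\subset(B/A)^*$ be the holomorphic subbundle whose generic fibre is the annihilator of the image of $\partial_z:A\to B/A$. For the pair of a harmonic map, we identify $\underline\fp^\C$ with its dual by the Killing form. Then Proposition \ref{prop-pair} shows that the generic fibre of $\fz$ is the centralizer of $\beta_z$ in $\underline\fp^\C$.

\begin{proposition}\label{prop-rank}
If $M=S^2$, then $2\rk\Theta\geq-\deg B-h^0(\fz(-1))$.
\end{proposition}

\begin{proof}
The space $\mathcal S=\ker\Theta^t$ contains the restrictions of the constant linear forms on $\V$. So the evaluation map $\mathcal S\otimes\cO\to B^*$ is surjective. Its kernel $R$ satisfies
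\[
H^0(R)=0,\qquad\deg R=\deg B,\qquad\rk R=b_2-\rk B=-\deg B-\rk\Theta .
\]
Thus $R=\bigoplus\cO(-c_i)$ with all $c_i\geq1$, and exactly $t=h^0(R(1))$ of the $c_i$ equal $1$. Therefore $-\deg B\geq2\rk R-t$, that is, $2\rk\Theta\geq-\deg B-t$.

A section of $R(1)$ is a pair $s_0,s_1\in\mathcal S$ with $s_0+zs_1=0$. It is determined by $s_1$, and $s_1$ vanishes at $\infty$. From $0=\Theta^t(zs_1)=s_1|_A\,\dd z$ we get $s_1|_A=0$. Then $\Theta^ts_1=0$ says that $s_1$ annihilates $\partial A$. So $s_1$ is a section of $\fz$ vanishing at $\infty$, and $t\leq h^0(\fz(-1))$.
\end{proof}

\section{Harmonic maps into compact symmetric spaces}

In this section $G$ is compact, so that $\V$ is positive definite.

\subsection{The index formula}

\begin{theorem}\label{thm-genus}
Let $\F:M\to G/K$ be a harmonic map of finite uniton type. Then
\[
2\ind\F+\nul\F=(1-g)\dim G/K+\rho(\F)+\tau_+-\tau_- ,
\]
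and $\nul\F=\tau_0+b_2-b_0$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm-index} to the pair of Proposition \ref{prop-pair}. Here $A_-$ and $E_-$ vanish, and $\nu(Q,\{0\})=\ind\F+\nul\F$.
\end{proof}

Theorem \ref{thm-A} follows from this theorem, Theorem \ref{thm-fut} and Corollary \ref{cor-sphere}. The Killing fields show that $\nul\F\geq\dim G/K$. So every harmonic two-sphere satisfies $\ind\F\leq\frac12\rho(\F)$.

\subsection{Index and energy}

\begin{lemma}\label{lem-square}
If $\pi_2(G/K)=0$, then $(\ad X)^2\fk^\C\neq0$ for every non-zero $X\in\fp^\C$.
\end{lemma}

\begin{proof}
Suppose not. The elements $X$ with $(\ad X)^2\fk^\C=0$ form a closed algebraic cone, invariant under the identity component of $K^\C$. By Borel's fixed point theorem it contains a highest weight vector $X$. Its weight is non-zero, since $\fk$ has no invariants in $\fp$. So $X$, $\bar X$ and $[X,\bar X]$ span the complexification of a $\sigma$-invariant subalgebra $\mathfrak{su}(2)\subset\fg$. Its orbit through $eK$ is a non-constant totally geodesic map $S^2\to G/K$, for which $\beta_z$ is a multiple of $X$ in suitable local frames.

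Decompose $\fg^\C$ orthogonally into $\sigma$-invariant irreducible modules of this subalgebra. Each is a string of weight lines, lying alternately in $\fk^\C$ and $\fp^\C$. Since $(\ad X)^2\fk^\C=0$, every line in $\fp^\C$ is an end of its string. Hence $\underline\fp^\C$ is a sum of parallel line bundles, mutually orthogonal for $Q$, on each of which $S'$ or $S''$ vanishes. By \eqref{eq-Q} the sphere is stable.

But a stable harmonic two-sphere in a simply connected irreducible compact symmetric space with $\pi_2=0$ is constant \cite{BRS,BR}. Applying this to the factors of the universal cover of $G/K$, we obtain a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C} (1)]
If $\pi_2(G/K)\neq0$, there is a non-constant harmonic sphere which minimizes the energy in its homotopy class \cite{SU}. So no such $c$ exists.

Assume $\pi_2(G/K)=0$. By Lemma \ref{lem-square} and compactness, the operator norm of $(\ad X)^2|_{\fk^\C}$ is at least $c_1|X|^2$ for all $X\in\fp^\C$. Hence the norm of $\ad X$ on $[X,\fk^\C]$ is at least $c_2|X|$. Here $c_1,c_2>0$ depend only on $G/K$.

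Let $\fz_+$ be the sum of the summands of positive degree in a splitting of $\fz$, so that $h^0(\fz(-1))=\deg\fz_+$. Let $C\subset B$ be the annihilator of $\fz_+$. Proposition \ref{prop-rank} says that $2\ind\F\geq-\deg C$. The fibres of $C$ contain $[\beta_z,\underline\fk^\C]\subset E$, and $C^\perp\supset B^\perp$. So the integrand in \eqref{eq-CW} is at least $c_2^2|\beta_z|^2$, and the claim follows.
\end{proof}

\section{Non-compact symmetric spaces and Willmore two-spheres}

\subsection{Comparison with the compact dual}

The map $\Theta$ does not involve the Hermitian form. So Proposition \ref{prop-pair} and Corollary \ref{cor-sphere} give the following result.

\begin{theorem}\label{thm-nuldual}
In the situation of Theorem \ref{thm-dual} we have $\rho(\F)=\rho(\F_U)$ and $\nul\F=\nul\F_U$. The map $\Theta$ of $\F$ has rank $\ind\F_U$.
\end{theorem}

From now on $G=SO^+(1,n+1)$ and $K=SO^+(1,3)\times SO(n-2)$. The compact dual is $SO(n+2)/SO(4)\times SO(n-2)$, as in \cite[Section 5]{DW}. The real form enters \eqref{eq-main} through the signed degrees, which we now compute.

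\begin{lemma}\label{lem-sdeg}
The pair of a harmonic map $\F:S^2\to G/K$ satisfies
\[
\sdeg A+\sdeg B=-\frac{n-2}{n}\,\rho(\F).
\]
\end{lemma}

\begin{proof}
Let $\fg=\fg_+\oplus\fg_-$ be a Cartan decomposition. Here $\fg_+=\mathfrak{so}(n+1)$ is positive and $\fg_-\cong\R^{n+1}$ is negative. Let $H=H_+\oplus H_-$ be the corresponding decomposition of the Hardy space of $\fg^\C$-valued functions on the unit disc.

In the notation of Proposition \ref{prop-pair}, $\Psi H$ is the closure of the orthogonal sum $\lambda^{-2}W_2\oplus\lambda^{-1}W_1$. Put $\Phi=\lambda^m\Psi$. It follows that
\[
H\supset\Phi H=C\oplus\lambda^{2m}H
\]
orthogonally, where $C$ is isometric to the sum of $A$, $B$ and a constant bundle. Split $C=C_+\oplus C_-$ into definite parts. Since $\deg C=-\rho(\F)$, it suffices to prove that $\deg C_-=\frac1n\deg C$.

Let $\pi_\pm$ be the projections of $\Phi H$ onto $C_\pm\oplus\lambda^{2m}H_\pm$, and let $\mathrm{pr}:H\to H_-$ be the projection. For $0\leq t\leq1$ put
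\[
T_t=\mathrm{pr}\circ(\pi_-+t\pi_+)\circ\Phi:H_-\to H_- .
\]
The vector $(\pi_-+t\pi_+)\Phi x$ has square at most $\langle x,x\rangle=-|x|^2$. Hence $|T_tx|\geq|x|$. By Lemma \ref{lem-nu} (2), applied in $\Phi H$, the operator $\pi_-\Phi$ maps $H_-$ onto $C_-\oplus\lambda^{2m}H_-$. So the cokernel of $T_0$ is the quotient of the constant bundle $H_-/\lambda^{2m}H_-$ by a copy of $C_-$. The cokernels of the $T_t$ therefore form a vector bundle of finite rank on $S^2\times[0,1]$. The operator $T_1$ is multiplication by the $(\fg_-,\fg_-)$ block $\phi$ of $\Phi$. We conclude that
\[
\deg(H_-/\phi H_-)=-\deg C_-,\qquad\deg(H/\Phi H)=-\deg C .
\]

We now use Bott periodicity in the form of \cite{At}. For a smooth map $\psi:S^2\times S^1\to GL(l,\C)$, the index bundle of the Toeplitz operators with symbols $\psi(z,\cdot)$ has degree $c_0\int\tr(\psi^{-1}\dd\psi)^3$, with a universal constant $c_0$. This integral is a homotopy invariant, and it does not change when $\psi$ is multiplied by $\lambda^m$.

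By the Cartan decomposition of $G$ we can deform $\Psi$ within $\Ad G$ to a map into $\Ad SO(n+1)$. The $(\fg_-,\fg_-)$ block of an isometry is always invertible, so $\phi$ is deformed as well. At the end of the deformation, the two integrals are in the ratio of the trace forms of $\mathfrak{so}(n+1)$ on $\R^{n+1}$ and on $\mathfrak{so}(n+1)\oplus\R^{n+1}$. This ratio is $1:((n-1)+1)=1:n$.
\end{proof}

\subsection{The second variation of the conformal Gauss map}

We recall the light cone formalism of \cite{BPP}; see also \cite[Section 2]{MPW}. The Lorentz product of $\R^{n+2}_1$ and its complex bilinear extension are denoted by a dot. A conformal immersion $y:S^2\to S^n$ has local lifts $Y$ to the light cone with $Y_z\cdot Y_{\bar z}=\frac12$. Its conformal Gauss map $\F:S^2\to G/K$ is the real Lorentzian subbundle $V$ whose complexification is spanned by $Y,Y_z,Y_{\bar z},Y_{z\bar z}$. The bundle $V^\perp$ is identified with the normal bundle of $y$, and we put $N=V^\perp\otimes\C$. There are a function $s$ and a local section $\kappa$ of $N$ such that
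\[
Y_{zz}=-\tfrac s2Y+\kappa,\qquad a_z=D_za+2(a\cdot D_{\bar z}\kappa)Y-2(a\cdot\kappa)Y_{\bar z}\quad\text{for }a\in\Gamma(N),
\]
and $\W(y)-4\pi=2i\int|\kappa|^2\,\dd z\wedge\dd\bar z$.

We identify $\underline\fp$ with $V\otimes V^\perp=\mathrm{Hom}(V^\perp,V)$, where $\xi$ corresponds to the skew endomorphism $\xi-\xi^t$. Then $(\,,)$ is $2n$ times the tensor product metric, and
\begin{equation}\label{eq-beta}
\beta_z=2\big(Y\otimes D_{\bar z}\kappa-Y_{\bar z}\otimes\kappa\big),\qquad
D_{\bar z}\beta_z=2Y\otimes\big(D_{\bar z}D_{\bar z}\kappa+\tfrac{\bar s}2\kappa\big).
\end{equation}
So for {\em every} conformal immersion the tension field of $\F$ lies in $Y\otimes V^\perp$, and
\begin{equation}\label{eq-rhoW}
\rho(\F)=\frac n\pi\big(\W(y)-4\pi\big).
\end{equation}
The immersion is Willmore if and only if $\F$ is harmonic \cite{Br,Ej2}, which we now assume. Put
\begin{equation}\label{eq-P}
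P=\mathrm{span}_\C\{Y,Y_{\bar z}\},\qquad\bP=P\otimes N\subset E=\underline\fp^\C,\qquad p=h^0(\bP).
\end{equation}
The bundles $P\subset V^\C$ and $\bP\subset E$ are maximal isotropic for the bilinear forms, and they are holomorphic for $D''$. Since $P/\C Y\cong T^{0,1}S^2$, we have $\deg(P/\C Y)=\deg P=-2$. Also $\deg N=0$, so $\chi(\bP)=0$. By \eqref{eq-beta}, $\beta'$ is a holomorphic section of $\bP\otimes K_M$, and it vanishes identically only if $y$ is round.

Let $I$ be the space of those $\xi\in\Gamma(\bP)$ for which $D''\xi$ has values in $Y\otimes N$. It contains $H^0(\bP)$. Locally its elements are the sections
\begin{equation}\label{eq-I}
Y_{\bar z}\otimes f-Y\otimes D_{\bar z}f,\qquad f\in\Gamma(N).
\end{equation}
Hence the projection from $I$ to $\Gamma((P/\C Y)\otimes N)$ is bijective. Its inverse $\iota$ is a first order differential operator with injective symbol.

\begin{proposition}\label{prop-split}
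There is an injective linear map $u\mapsto\xi_u$ from complexified normal fields to $\Gamma(E)$, and a $Q$-orthogonal decomposition into three summands
\[
\Gamma(E)=\{\xi_u\}\oplus\Gamma(Y\otimes N)\oplus(I\oplus\bar I),
\]
with the following properties.
\begin{enumerate}
\item $Q(\xi_u,\xi_u)=n\Hess\W(u,u)$.
\item $Q$ is positive definite on $\Gamma(Y\otimes N)$.
\item $Q$ vanishes on $I$ and on $\bar I$. An element of $I$ is $Q$-orthogonal to $\bar I$ if and only if it lies in $H^0(\bP)$.
\end{enumerate}
In particular $\nul Q=\nul y+2p$.
\end{proposition}

\begin{proof}
Let $u$ be a real normal field, and take a variation of $y$ with velocity $u$. By uniformization with parameters, we can reparametrize it by diffeomorphisms fixing $0,1,\infty$ so that all the immersions $y_t$ are conformal. The new velocity is $u+\dd y(X)$, where $X$ is the unique vector field vanishing at $0,1,\infty$ which makes the variation infinitesimally conformal. It depends linearly on $u$. Hence so does the velocity $\xi_u$ of the conformal Gauss maps $\F_t$. Applying \eqref{eq-rhoW} to $y_t$ gives (1). We extend $u\mapsto\xi_u$ complex linearly.

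Let $\Sigma=\Gamma(\bP+\bar\bP)$ be the space of sections $\xi$ with $\xi^tY=0$. Differentiating $Y_t\in V_t$ shows that $-\xi_u^tY$ represents $u$. Hence $\Gamma(E)=\{\xi_u\}\oplus\Sigma$. The tension field of $\F_t$ lies in $Y_t\otimes V_t^\perp$ and vanishes for $t=0$. So its derivative at $t=0$ lies in $Y\otimes V^\perp$. Up to sign, this derivative is the Jacobi operator applied to $\xi_u$. Therefore $Q(\xi_u,\Sigma)=0$. By \eqref{eq-I} we have $\Sigma=\Gamma(Y\otimes N)\oplus I\oplus\bar I$.

Now let $\xi\in\Gamma(\bP)$ and $\eta\in\Sigma$. Since $\beta_z\in\bP$ and $P$ is isotropic,
\[
[\beta_z,\xi]\in\C\,Y\wedge Y_{\bar z},\qquad[\beta_z,\eta]\in\Lambda^2(P+\bar P)\oplus\Lambda^2N .
\]
These two spaces are orthogonal, because $Y$ is orthogonal to $P+\bar P$ and to $N$. So \eqref{eq-Q} reduces to
\[
Q(\xi,\eta)=\langle\!\langle D''\xi,D''\eta\rangle\!\rangle .
\]
As $D_{\bar z}(Y\otimes c)\equiv Y_{\bar z}\otimes c$ modulo $Y\otimes N$, this proves (2). It also gives $Q(I,\Gamma(\bP))=0$, and by conjugation $Q(\bar I,\Gamma(\bar\bP))=0$.

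Finally, let $\xi\in I$ with $D_{\bar z}\xi=Y\otimes w$, and let $\eta=Y_z\otimes f-Y\otimes D_zf\in\bar I$. Since $Y\cdot Y_{z\bar z}=-\frac12$, the integrand of $Q(\xi,\eta)$ is a non-zero constant multiple of $w\cdot\bar f$. As $f$ is arbitrary, $\xi$ is orthogonal to $\bar I$ if and only if $w=0$. This proves (3). Hence $\ker Q$ is the direct sum of $H^0(\bP)$, its conjugate, and the space of those $\xi_u$ with $u\in\ker\Hess\W$.
\end{proof}

\subsection{The index of Willmore two-spheres}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Let $\mathcal I$ be the closure of $I$ in $L^2_1(E)$. The operator $\iota$ maps $L^2_2((P/\C Y)\otimes N)$ isomorphically onto $\mathcal I$. We compute $\nu(Q,\mathcal I)$ in two ways.

First, $\mathcal I^\perp$ is the kernel of the differential operator $\mathcal R$ obtained by composing the Jacobi operator with the formal adjoint of $\iota$. Its symbol is surjective, so $\mathcal R\mathcal R^*$ is elliptic. Using the generalized inverse, $1-\mathcal R^*(\mathcal R\mathcal R^*)^{-1}\mathcal R$ is a pseudodifferential projection of order zero onto $\ker\mathcal R$. Hence the smooth sections are dense in $\mathcal I^\perp$. By Proposition \ref{prop-split} they form the space
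\[
\{\xi_u\}\oplus\Gamma(Y\otimes N)\oplus I\oplus\overline{H^0(\bP)},
\]
on which $Q$ has index $\ind y$. Moreover $\mathcal I\cap\ker Q=H^0(\bP)$. Lemma \ref{lem-nu} (2) gives $\nu(Q,\mathcal I)=\ind y+\nul y+p$, and therefore
\begin{equation}\label{eq-first}
2\nu(Q,\mathcal I)-\nul Q=2\ind y+\nul y .
\end{equation}

Second, by \eqref{eq-I} we have $\iota=jR$ up to a compact operator. Here $j$ is the inclusion of $L^2_1(Y\otimes N)$, and $R$ is, up to a bundle isomorphism, a $\bar\partial$-operator on $(P/\C Y)\otimes N$. By Riemann--Roch, $\Index R=-(n-2)$.

Choose a future timelike section $e$ of $V$ and take $E_-=e\otimes N$. The sections $v_t=(1-t)(1,y)+te$ of $V$ vanish nowhere and satisfy $v_t\cdot v_t\leq0$ for $0\leq t\leq1$. So the operators $c\mapsto v_t\otimes c$ from $L^2_1(N)$ to $L^2_1(E)$ are admissible. They join $j$ to the inclusion of $L^2_1(E_-)$. By Lemma \ref{lem-nu} (1),
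\[
\nu(Q,\mathcal I)=\nu\big(Q,L^2_1(E_-)\big)+(n-2).
\]
We have $\rk E_+-\rk E_-=2(n-2)$. So Theorem \ref{thm-index}, Lemma \ref{lem-sdeg} and \eqref{eq-rhoW} yield
\[
2\nu(Q,\mathcal I)-\nul Q=4(n-2)+\frac{n-2}{\pi}\big(\W(y)-4\pi\big)=(n-2)\frac{\W(y)}\pi .
\]
Together with \eqref{eq-first} this proves \eqref{eq-B1}.

By Theorem \ref{thm-nuldual} and Proposition \ref{prop-split}, $\nul\F_U=\nul y+2p$. So Theorem \ref{thm-A}, applied to $\F_U$, reads
\[
2\ind\F_U+\nul y+2p=4(n-2)+\frac n\pi\big(\W(y)-4\pi\big).
\]
Subtracting this from \eqref{eq-B1} gives \eqref{eq-B2}.
\end{proof}

\subsection{Stable Willmore two-spheres}

For $n=4$ the bundle $N$ is the sum of two parallel isotropic line bundles $N_1$ and $N_2$. We call $y$ {\em superconformal} if $\kappa$ takes values in one of them.

Let $y$ be a non-round Willmore sphere in $S^n$, $n\geq4$. Let $r_0$ be the number of summands of non-negative degree in a splitting of $\bP$. Let $\fz'$ be the subbundle of $E/\bP\cong\bP^*$ generated by the image of $\fz$, and let $r_1$ be its rank.

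\begin{lemma}\label{lem-r}
We have
\begin{equation}\label{eq-r}
\ind y\geq(n-4)\,\frac{\W(y)-4\pi}{4\pi}+\frac{r_0-r_1}2 .
\end{equation}
Moreover $r_1\leq n-2$. Equality is only possible if generically $\beta_z=v\otimes a$ with $a\cdot a=0$.
\end{lemma}

\begin{proof}
We have $h^0(\bP(-1))=p-r_0$. By Serre duality and $\chi(\bP)=0$,
\[
h^0(\fz'(-1))\leq h^0(\fz'(-2))+r_1\leq h^0(\bP^*\otimes K_M)+r_1=p+r_1 .
\]
So $h^0(\fz(-1))\leq2p-r_0+r_1$. By Proposition \ref{prop-rank}, Theorem \ref{thm-nuldual} and \eqref{eq-rhoW},
\[
\ind\F_U\geq n\,\frac{\W(y)-4\pi}{4\pi}-p+\frac{r_0-r_1}2 .
\]
Inserting this into \eqref{eq-B2} gives \eqref{eq-r}.

To bound $r_1$, consider $X=\beta_z:N\to P$ at a generic point. An element $\xi:N\to V^\C$ commutes with $X$ if and only if $X^t\xi$ and $\xi X^t$ are symmetric.

Suppose that $X$ has rank two, and let $L=\im X^t$. Then $\ker X^t=P$, so $X^t\xi$ determines $\xi$ modulo $\bP$. The symmetric map $\xi X^t$ annihilates $P$, so its image lies in $P$. Hence $X^t\xi$ is symmetric, has image in $L$, and annihilates $L$. It therefore lies in the symmetric square of $L\cap L^\perp$, where orthogonality now refers to the bilinear form. Since $\dim(L\cap L^\perp)\leq\min(2,n-4)$, we get $r_1\leq n-3$.

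Suppose that $X=v\otimes a$ has rank one, and let $v,w$ be a basis of $P$. The two conditions say that $\xi^tv\in\C a$ and $\xi a\in\C v$. The second one implies that $\xi^tv$ and $\xi^tw$ lie in $a^\perp$. These two vectors determine $\xi$ modulo $\bP$. So $r_1\leq\dim(\C a\cap a^\perp)+n-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C} (2) and (3)]
Let $y$ be non-round and $n\geq5$. We claim that $r_0\geq2$. Write $P=\cO(l)\oplus\cO(-2-l)$ with $l\geq-1$. The bundle $N$ is self-dual of rank at least three, so it has at least two summands of non-negative degree. This proves the claim for $l\geq0$. If $l=-1$, then $\bP\cong N(-1)\oplus N(-1)$, so $r_0$ is even. It is positive because $\beta'\neq0$. Now Lemma \ref{lem-r} gives $r_0-r_1\geq4-n$, and the first inequality in (2) follows.

It remains to see that $\W(y)>6\pi$. If $y$ lies in a four-sphere, then $\W(y)\in4\pi\mathbb Z$ by \cite{Br,Mo}, and so $\W(y)\geq8\pi$. Otherwise the values of $Y$ span a space of dimension at least $7$. Regard $y$ as a Willmore sphere in $S^{n+1}$. The reflection in $S^n$ splits off the Hessian in the new normal direction, and by \eqref{eq-B1} this summand satisfies $2\ind+\nul=\W(y)/\pi$. Its kernel contains the M\"obius fields, whose components are the functions $v\cdot Y$ with $v$ constant. Hence $\W(y)\geq7\pi$. This proves (2).

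Round spheres minimize $\W$, so (3) holds for $n\geq5$. For $n=3$, a non-round Willmore sphere has $\W=4\pi m$ with $m\geq4$ \cite{Br}, and its index is $m-3$ \cite{HKM}.

Let $n=4$. If $y$ is not superconformal, then the components of $\beta'$ in $P\otimes N_1$ and in $P\otimes N_2$ are both non-zero. So $r_0\geq2$, while $r_1\leq1$ by Lemma \ref{lem-r}. By \eqref{eq-r}, $y$ is unstable. Conversely, write $\kappa=\kappa_1+\kappa_2$ according to $N=N_1\oplus N_2$. By the Ricci equation, $\int(|\kappa_1|^2-|\kappa_2|^2)$ is a fixed multiple of the normal Euler number. So a superconformal immersion minimizes $\W$ in its regular homotopy class, as is well known, and it is stable.
\end{proof}

We close by comparing the formulas with some known values.

\begin{example}\
\begin{enumerate}
\item For a harmonic sphere of area $4\pi d$ in $S^n$, Theorem \ref{thm-A} reads
\[
2\ind+\nul=n+4d(n-1).
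\]
The full sphere of constant curvature in $S^{2l}$ has $d=l(l+1)/2$ and index $l(l-1)(2l+1)$ \cite{Ej1}. The formula gives the nullity $2l(2l+1)$, which is the real dimension of $SO(2l+1,\C)$.
\item For a non-round Willmore sphere in $S^3$ of energy $4\pi m$, formula \eqref{eq-B1} and \cite{HKM} show that the nullity is always $2m+6$.
\item The Veronese sphere in $S^4$ is superconformal with $\W=12\pi$. So it has index $0$ and nullity $24$, the real dimension of the space of twisted cubics in the twistor space $\C P^3$. In $S^5$, the Hessian in the new normal direction is a positive multiple of $\Delta(\Delta-2)$ \cite{We}. The lowest eigenvalues of the Laplacian $\Delta$ are $0,\frac23,2$, with multiplicities $1,3,5$. This direction therefore has index $3$ and nullity $6$, and indeed $2\cdot3+6=\W/\pi$.
\end{enumerate}
\end{example}

\end{document}
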